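# The chromatic vanishing conjecture holds for n < p and fails for p = 2, n = 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** The chromatic vanishing conjecture asserts that the Witt vectors and the Lubin–Tate ring have the same Morava stabilizer cohomology. It was known at heights at most two, and rationally at all heights. We disprove it at the prime 2 and height 4. We prove it whenever the height is less than $p$, and in degrees at most $p-2$ at every height. It follows that the exotic $K(3)$-local Picard group vanishes at the prime 5.

## 1. Introduction

Let $E_n$ be Morava $E$-theory at height $n$ and prime $p$, so that $\pi_0E_n=W[[u_1,\dots,u_{n-1}]]$ with $W=W(\mathbb F_{p^n})$. Let $G=\mathcal O_D^\times$ be the stabilizer group, where $D$ is the division algebra of invariant $1/n$ over $\mathbb Q_p$. Put $\mathbb G_n=G\rtimes\mathrm{Gal}(\mathbb F_{p^n}/\mathbb F_p)$. All group cohomology is continuous.

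**Chromatic vanishing conjecture** ([BGH, Conj. 1.1.4], [BB, Conj. 3.31]). *For all $n$, $p$ and $s$, the map*
$$\iota_s:H^s(\mathbb G_n,W)\longrightarrow H^s(\mathbb G_n,\pi_0E_n)$$
*is an isomorphism.*

**Previous results.** Height one is trivial. Height two follows from explicit computations of Shimomura–Yabe [SY], Goerss–Henn–Mahowald [GHM], Beaudry–Goerss–Henn [BGH] and others. At every height, Barthel–Schlank–Stapleton–Weinstein proved that $\iota_s$ is split injective with cokernel killed by some power of $p$ [BSSW, Thm. B]. A recent preprint of OpenAI [OA] proves that all $H^s(G,\pi_tE_n/p)$ are finite. To my knowledge, the conjecture had not been decided for any pair $(p,n)$ with $n\ge3$.

**Theorem A.** *The conjecture is false for $p=2$, $n=4$. So is its version modulo $2$.*

**Theorem B.** *Let $p$ be odd. The map $\iota_s$ and its analogue modulo $p$ are isomorphisms in each of the following cases:*

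1. *$n<p$ and $s$ is arbitrary;*
2. *$s\le p-2$ and $n$ is arbitrary;*
3. *$n=p$ and $s$ is arbitrary, provided that all $H^j(G,\pi_0E_n/p)$ are finite.*

The hypothesis in (3) is supplied by [OA, §1.2]. Nothing else here depends on that preprint. I do not decide the full conjecture for the remaining pairs with $n>p$.

**Corollary C.** *At $p=5$, the exotic $K(3)$-local Picard group $\kappa_3$ is zero.*

*Proof.* Culver and Zhang [CZ, Thm. C] show that $\kappa_3=0$ at $p=5$ if $H_0(\mathbb G_3,\mathbb F_{p^3})\to H_0(\mathbb G_3,\pi_0E_3/p)$ is an isomorphism. By Poincaré duality, this follows from Theorem B(1) modulo $p$ in degree 9. ∎

**Method.** For Theorem B we restrict the Lubin–Tate group to the locus where its height drops to zero and trivialize it there. The resulting cover, like Torii's in coheight one [T], carries commuting actions of two groups, so information can be moved from one group to the other. The second group here is $GL_n(\mathbb Z_p)$, and the other quotient is Drinfeld's space. This cover was used rationally in [BSSW]. We instead transfer Frobenius and Galois structures on prismatic cohomology across it. These structures remove the bounded error in the comparison.

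For Theorem A, Torii's description of the invariants on the coheight-one stratum lets us map the cokernel of Frobenius to a simpler module. We then detect cohomology on an element of order four.

## 2. A reduction

Put $d=n-1$. For an algebraic extension $k$ of $\mathbb F_{p^n}$, write
$$W=W(k),\qquad R=W[[u_1,\dots,u_d]],\qquad A=R/p=k\oplus\mathfrak m .$$
Let $\Omega_A^i$ denote continuous differential forms over $k$, and let $F$ be the $p$-th power map.

Suppose $M$ is a finitely generated $A$-module with continuous semilinear $G$-action. The spaces $H^s(G,M/\mathfrak m^jM)$ are finite-dimensional, so
$$H^s(G,M)=\varprojlim_j H^s(G,M/\mathfrak m^jM).\tag{2.1}$$
This is a product of copies of $k$. Whether it vanishes, or is finite-dimensional, is unchanged by extending $k$.

Take $k=\mathbb F_{p^n}$. By Galois descent [BG, Lemma 1.32], we may replace $\mathbb G_n$ by $G$ in the conjecture. The module $R/W$ is $p$-torsion-free with reduction $\mathfrak m$. Thus $H^j(G,R/W)$ is a pro-$p$ group whose quotient by $p$ embeds in $H^j(G,\mathfrak m)$. Consequently:

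- If $H^j(G,\mathfrak m)=0$ for $j\le s$, then $\iota_s$ and its analogue modulo $p$ are isomorphisms.
- If the conjecture holds for $(p,n)$, integrally or modulo $p$, then $H^*(G,\mathfrak m)=0$. In particular, $F$ is bijective on $H^*(G,A)$.

## 3. The counterexample

In this section $p=2$, $n=4$ and $k=\mathbb F_{16}$. Put $L^j=\pi_{2j}E_4/2$ and $L=L^1$. Thus $L^0=A$, and $v_i\in L^{2^i-1}$ is invariant modulo $v_1,\dots,v_{i-1}$. The action of $G$ on $L^j$ factors through $\bar G=G/\{\pm1\}$. Set
$$B=A/F(A),\qquad N=L^2/v_1L.$$
By §2, it suffices to show that $H^*(G,B)\neq0$.

### 3.1. A map from B to N

**Lemma 3.1.** $N^G=0$.

*Proof.* We first show that $k((u_3))^G=k$, as in [T, §4]. Otherwise $k((u_3))$ would be finite over its fixed field, so a finite-index subgroup of $G$ would fix $k[[u_3]]$. This subgroup would lift to automorphisms of the formal group over $k[[u_3]]$. The endomorphism ring of that group would then have $\mathbb Z_2$-rank at least 16. But its generic fibre has height three, so the rank is at most 9.

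Suppose $N$ has a nonzero invariant. Divide it by the largest possible power $v_2^m$ and reduce modulo $v_2$. This gives a nonzero invariant $b\in L^j/(v_1,v_2)$ with $j=2-3m$. Then $b^7/v_3^j\in k((u_3))^G=k$, so $j=7\,\mathrm{ord}_{u_3}(b)$. But $2-3m$ is never a nonnegative multiple of 7. ∎

Gross and Hopkins identify the top continuous differential forms of $\pi_0E_n$ over $W$ with $\pi_{2n}E_n$, equivariantly up to a determinant twist [HG, St]. The determinant is trivial modulo 2. Hence $\Omega^3_A\otimes L^{-4}$ has a $G$-invariant generator $\kappa$.

The Cartier operator $\mathcal C$ gives an equivariant surjection
$$\mathcal C:\Omega_A^3\otimes L^{-4}\to\Omega_A^3\otimes L^{-2},\qquad \eta\otimes\ell^2\mapsto \mathcal C(\eta)\otimes\ell\quad(\ell\in L^{-2}).$$
Define an equivariant additive surjection
$$\Psi:A\to L^2,\qquad \Psi(f)=\mathcal C(f\kappa)/\kappa .$$
It satisfies $\Psi(f^2)=f\Psi(1)$. Lemma 3.1 gives $\Psi(1)\in v_1L$. So $\Psi$ induces a continuous equivariant surjection $\bar\Psi:B\to N$.

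### 3.2. Elements of order four

Let $\sigma\in G$ satisfy $\sigma^2=-1$. Such elements exist because $\mathbb Q_2(i)$ embeds in $D$. For an $\mathbb F_2[\bar G]$-module $M$, put
$$\mathsf T(M)=\ker(1+\sigma)/\mathrm{im}(1+\sigma).$$
This is the Tate cohomology, in any degree, of the subgroup $\langle\sigma\rangle\subset\bar G$ of order two. The following coordinates are of the kind used in [BHSZ].

**Lemma 3.2.** *There are a generator $w$ of $L$ and coordinates $A=k[[x_1,x_2,e]]$ such that, with $\lambda=1+e$,*
$$\sigma x_1=x_2,\qquad\sigma x_2=x_1,\qquad\sigma\lambda=\lambda^{-1},\qquad\sigma w=\lambda w.$$
*With $y=x_1x_2$ and $\delta=w\cdot\sigma w$, we have*
$$\mathsf T(A)=k[[y]],\qquad \mathsf T(L)=0,\qquad \mathsf T(L^2)=k[[y]]\delta .$$

*Proof.* An element $g\in G$ acts on the complex orientation by a series
$$f_g(x)=x+a_1(g)x^2+a_2(g)x^3+\cdots,\qquad a_j(g)\in L^j.$$
We have $f_{gh}=(gf_h)\circ f_g$, and $f_{-1}=[-1](x)$ modulo 2. Write $a_j=a_j(\sigma)$.

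Modulo $\mathfrak m$, the series $f_\sigma$ is an automorphism with square $-1$. Thus $(f_\sigma-1)^2=-2f_\sigma$ in the endomorphism ring, and $f_\sigma-1$ has height two. So $a_1$ and $a_2$ vanish modulo $\mathfrak m$, and $a_3$ is a unit.

Now $[-1](x)=x+v_1x^2+\cdots$, and modulo $v_1$ it equals $x+v_2x^4+\cdots$. Comparing coefficients in $(\sigma f_\sigma)\circ f_\sigma=[-1]$ gives
$$a_1+\sigma a_1=v_1,\qquad a_3+\sigma a_3+a_1^2\,\sigma a_1+a_1\,\sigma a_2\equiv v_2\pmod{v_1}.\tag{3.1}$$
By Hensel's lemma, choose $w$ with $a_3=cw^3$ and $c\in k^\times$. Put $\lambda=\sigma w/w$, $e=\lambda-1$, $x_1=a_1/w$ and $x_2=\sigma x_1$. We have $e\in\mathfrak m$, since $\sigma$ has 2-power order. By (3.1),
$$v_1/w\equiv x_1+x_2\pmod{\mathfrak m^2},\qquad v_2/w^3\equiv ce\pmod{(v_1/w,\mathfrak m^2)}.$$
Hence $x_1+x_2$ and $e$ are independent in the three-dimensional space $\mathfrak m/\mathfrak m^2$. Both are fixed by $\sigma$ there, and $x_1$ is not. So $x_1,x_2,e$ are coordinates.

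The monomials $x_1^ax_2^b$ with $a\ne b$ contribute induced modules, which have no Tate cohomology. It remains to consider $k[[e]]$ and $k[[e]]w$. The ring $k[[e]]$ is free on $1,\lambda$ over $k[[z]]$, where $z=\lambda+\lambda^{-1}$. The operator $1+\sigma$ sends these generators to $0$ and $z$, so $\mathsf T(k[[e]])=k$. The module $k[[e]]w$ is free over $k[[z]]$ on $w,\sigma w$, so $\mathsf T(k[[e]]w)=0$. Finally, $\delta$ is a $\sigma$-invariant generator of $L^2$. ∎

**Lemma 3.3.** *The map $\mathsf T(\bar\Psi):\mathsf T(B)\to\mathsf T(N)$ is bijective.*

*Proof.* Squaring is injective on $\mathsf T(A)$, so $\mathsf T(B)=k[[y]]/k[[y^2]]$. Since $\mathsf T(L)=0$, we have $\mathsf T(N)=k[[y]]\delta$.

The form $\nu=dx_1\wedge dx_2\wedge d\lambda/\lambda$ is $\sigma$-invariant. So $\kappa=\gamma\nu\otimes\delta^{-2}$ for a $\sigma$-invariant unit $\gamma$. Write $\mathcal C(f\nu)=\mathcal C_0(f)\nu$. Then
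$$\Psi(f)=\gamma^{-1}\mathcal C_0(\gamma f)\delta,\qquad \mathcal C_0(b_0^2+yb_1^2)=b_1\quad(b_0,b_1\in k[[y]]).$$
The class of $\Psi(1)$ in $\mathsf T(L^2)=\mathsf T(N)$ is zero. Hence the class of $\gamma$ in $k[[y]]^\times$ is a square, say $b^2$. On Tate cohomology we therefore have
$$\Psi(b_0^2+yb_1^2)=b^{-1}b_1\delta .$$
This proves the lemma. ∎

### 3.3. Detection

**Lemma 3.4.** *Let $M$ be a profinite $\mathbb F_2[[\bar G]]$-module with $\mathsf T(M)=0$ for every $\sigma$ with $\sigma^2=-1$. Then $H^s(\bar G,M)=0$ for $s\gg0$.*

*Proof.* It suffices to treat the Sylow pro-2 subgroup $P$ of $\bar G$.

A finite 2-subgroup of $D^\times$ is cyclic or generalized quaternion. In the second case $D$ would contain a quaternion algebra over $\mathbb Q_2$, and so would be a tensor product of two quaternion algebras. This is impossible, since its Brauer class has order four. Thus the finite subgroups of $P$ are cyclic, and each involution is the image of some $\sigma$. A module over a cyclic 2-group in characteristic two is free if it is free over the subgroup of order two. Hence the Pontryagin dual $M^\vee$ is free over every finite subgroup of $P$.

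We now use Serre's tensor induction argument, in the profinite form of [Sy, Thm. 5.2]. Choose an open normal uniform subgroup $U\subset P$ and a finite resolution of $\mathbb F_2$ by finite free $\mathbb F_2[[U]]$-modules. Tensor induction gives a finite resolution of $\mathbb F_2$ by modules $\mathbb F_2[[Z_i]]$, where the $Z_i$ are profinite $P$-sets on which $U$ acts freely.

The group $H^1(P,C(Z_i,M^\vee))$ is a module over the ring $C(Z_i/P,\mathbb F_2)$ of continuous functions. By Shapiro's lemma, its localization at the orbit of $z$ is $H^1(P_z,M^\vee)$. This is zero because $P_z$ is finite. So the group vanishes.

Since $P$ is pro-2, it follows that $C(Z_i,M^\vee)$ is injective. Its dual $M\widehat\otimes\mathbb F_2[[Z_i]]$ is therefore a product of copies of $\mathbb F_2[[P]]$. Such a module is coinduced from $U$ and has no cohomology above $\mathrm{cd}\,U$. These modules form a finite resolution of $M$. ∎

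**Proof of Theorem A.** Apply Lemmas 3.3 and 3.4 to $\ker\bar\Psi$. We obtain $H^s(\bar G,B)\cong H^s(\bar G,N)$ for $s\gg0$.

The function $g\mapsto a_1(g)^2$ is a cocycle with values in $N$. It descends to $\bar G$ because $a_1(-1)=v_1$. Let $\beta\in H^1(\bar G,N)$ be its class. By (3.1), its value at $\sigma$ is
$$a_1^2\equiv a_1\,\sigma a_1=y\delta\pmod{v_1}.$$
This is nonzero in $\mathsf T(N)$, so $\beta$ restricts nontrivially to $\langle\sigma\rangle$.

Choose a finite quotient $Q$ of $\bar G$ in which $\sigma$ is nontrivial. Let $\zeta\in H^*(\bar G,\mathbb F_2)$ be the Stiefel–Whitney class of degree $|Q|/2$ of the regular representation of $Q$. It restricts to the generator of $H^{|Q|/2}(\langle\sigma\rangle,\mathbb F_2)$. By periodicity, every $\beta\zeta^j$ restricts nontrivially. Hence $H^*(\bar G,B)\neq0$.

Let $s_0$ be the least degree with $H^{s_0}(\bar G,B)\ne0$. The Hochschild–Serre spectral sequence for $\{\pm1\}\subset G$ has $E_2^{a,b}=H^a(\bar G,B)$ for all $b\geq0$. The term $E_2^{s_0,0}$ survives, so $H^{s_0}(G,B)\neq0$. Thus $F$ is not bijective on $H^*(G,A)$, and §2 finishes the proof. ∎

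## 4. The Drinfeld side

From now on $p$ is odd, $n\ge2$ and $k=\overline{\mathbb F}_p$. Let $K=W[1/p]$, and let $C$ be its completed algebraic closure. Put $\mathcal O=\mathcal O_C^\flat$ and $t=p^\flat$, so that $\mathcal O/t=\mathcal O_C/p$. The word *almost* refers to the maximal ideal of $\mathcal O$. We give $t$ valuation 1 and write $t^c$ for an element of valuation $c\in\mathbb Q$.

Let $X$ be the generic fibre of $\operatorname{Spf}R$ over $C$, an open polydisc. Let $\mathcal H\subset\mathbb P^d_C$ be the complement of the $\mathbb Q_p$-rational hyperplanes, and put $J=GL_n(\mathbb Z_p)$. We use two theorems.

- **The two towers** (Faltings, Fargues, Scholze–Weinstein; see [BSSW, Thm. 3.9.1]). There is an isomorphism of v-stacks $\mathcal Y:=[X/G]\cong[\mathcal H/J]$. It is defined over $K$, so it commutes with $\mathrm{Gal}_K$.
- **Drinfeld cohomology** [CDN, Thm. 1.1]. There is a topological $J\times \mathrm{Gal}_K$-equivariant isomorphism $H^b(\mathcal H,\mathbb F_p(b))\cong\mathrm{Sp}_b(\mathbb F_p)^*$. Here $\mathrm{Sp}_b(\mathbb F_p)$ is a generalized Steinberg representation. It is admissible, and $\mathrm{Gal}_K$ acts trivially on it.

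**Proposition 4.1.** *The space $V^s=H^s(\mathcal Y,\mathbb F_p)$ is finite and has a full flag stable under $\mathrm{Gal}_K$. The map $V^s\otimes\mathcal O\to H^s(\mathcal Y,\mathcal O^{\flat+})$ is an almost isomorphism.*

A related comparison with compact supports appears in [PY]. We give a direct proof using the covering method of Schneider–Stuhler [SS]. On a rigid space, let $\mathcal Q$ be the étale sheaf $\operatorname{coker}(\mathcal O_C/p\to\mathcal O^+/p)$. Scholze's primitive comparison theorem [Sc1, Thm. 5.1] says that $H^*(\mathbb P^m,\mathcal Q)$ is almost zero.

**Lemma 4.2.** *Let $f:T\to Z$ be a closed unit disc bundle in a line bundle over a quasi-compact separated rigid space. Let $m_c$ be fibrewise multiplication by $c$. Then $m_{p^8}^*=m_0^*$ on $H^*(T,\mathbb F_p)$, and this holds almost on $H^*(T,\mathcal Q)$.*

*Proof.* Let $\mathcal F$ be $\mathbb F_p$ or $\mathcal O^+/p$, and work almost in the second case. Both sheaves commute with restriction to the zero section [Sc2, Lemma 3.14]. Thus $Rf_*\mathcal F=\mathcal F\oplus Rf_*j_!j^*\mathcal F$, where $j$ is the inclusion of the complement of that section.

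The stalks of the second summand compute the reduced cohomology of a closed disc over a complete algebraically closed field $C'$. We claim that this cohomology lies in degrees 0 and 1 and is killed by $m_{p^2}^*$.

For $\mathbb F_p\cong\mu_p$, it is the group of units modulo $p$-th powers, placed in degree one [Be, §6.1]. (Constant sheaves are overconvergent, so points of rank one suffice.) A unit is a constant times $1+xq(x)$ with $|q|<1$. This is a $p$-th power on $|x|\le|p|^2$.

For $\mathcal O^+/p$, extract all $p$-power roots of $x$. Each finite stage is a finite map that is a Galois cover away from $0$. So descent holds for $j_!j^*\mathcal F$, as one checks on stalks. The limit is affinoid perfectoid, and the reduced cohomology is therefore
$$\bigoplus_{a\in\mathbb Z[1/p],\ a>0}H^*\big(\mathbb Z_p(1),(\mathcal O_{C'}/p)\,x^a\big).$$
The map $m_{p^2}^*$ multiplies the $a$-th summand by $p^{2a}$. This is zero if $a$ is an integer. If $a$ has denominator $p^r>1$, the summand is killed by $\zeta_{p^r}-1$, whose valuation is at most $2p^{-r}\le2a$. This proves the claim.

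By the Leray spectral sequence, $m_{p^4}^*$ kills the reduced cohomology of both sheaves on $T$. The long exact sequence then shows that $m_{p^8}^*$ almost kills that of $\mathcal Q$. ∎

For a primitive linear form $\ell\in\mathbb Z_p^n$ and an integer $r\ge0$, put
$$T_r(\ell)=\{z\in\mathbb P^d:|\ell(z)|\ge|p|^r\|z\|\},\qquad U_r=\bigcap_\ell T_r(\ell).$$
The set $T_r(\ell)$ depends only on $\ell$ modulo $p^{r+1}$. The $U_r$ are quasi-compact and $J$-stable, and they exhaust $\mathcal H$.

**Lemma 4.3.** *For every $r$ there is $r'$ such that restriction from $U_{r'}$ to $U_r$ has finite image on $H^*(-,\mathbb F_p)$ and almost zero image on $H^*(-,\mathcal Q)$.*

*Proof.* First consider a finite nonempty union $T_r=\bigcup_iT_r(\ell_i)$. Choose a basis $z_0,\dots,z_d$ of $\mathbb Z_p^n$ so that the span of the $\ell_i$ is generated by the $p^{a_j}z_j$, with $a_0=0$ and $0\le a_j\le\infty$. Then
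$$T_r=\{\max_j|p^{a_j}z_j|\ge|p|^r\max_j|z_j|\}.$$
Some interval $(\rho,\rho+8]\subset(r,r+8n]$, with $\rho$ an integer, contains no $a_j$. Let $I=\{j:a_j\le\rho\}$. For $\rho'\in\{\rho,\rho+8\}$ we have
$$T_{\rho'}=\{|p^{\rho'}z_i|\le\max_{j\in I}|p^{a_j}z_j|\ \text{ for all } i\notin I\}.$$
So $T_{\rho+8}$ is a polydisc bundle over $\mathbb P^{|I|-1}$, and $T_\rho$ is its image under multiplication by $p^8$. Apply Lemma 4.2 to each fibre coordinate. Restriction from $T_{r+8n}$ to $T_r$ then factors, almost in the case of $\mathcal Q$, through the cohomology of projective space. It thus has the two required properties.

Now take $r'=r+8n(2d+1)$, and fix representatives of the primitive forms modulo $p^{r'+1}$. For $\rho\le r'$ there is a Mayer–Vietoris spectral sequence
$$E_1^{-q,j}=\bigoplus_{\ell_0<\dots<\ell_q}H^j\Big(\bigcup_iT_\rho(\ell_i),\mathcal F\Big)\Longrightarrow H^{j-q}(U_\rho,\mathcal F).$$
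Only $0\le j\le2d$ contribute [Hu, §2.8], so each abutment has a filtration with at most $2d+1$ steps. Work modulo finite groups, respectively almost zero modules. Lowering $\rho$ by $8n$ then induces zero on the graded pieces. A composite of $2d+1$ such maps is zero. ∎

*Proof of Proposition 4.1.* Since $U_r$ is quasi-compact, there are spectral sequences
$$H^a(J,H^b(U_r,\mathcal F))\Longrightarrow H^{a+b}([U_r/J],\mathcal F)$$
with discrete coefficient modules, for $\mathcal F=\mathbb F_p$, $\mathcal O_C/p$ and $\mathcal O^+/p$.

By Lemma 4.3, the tower $H^b(U_r,\mathbb F_p)$ is pro-isomorphic to a tower of finite modules. Its limit is $\mathrm{Sp}_b(\mathbb F_p)^*(-b)$, which is finitely generated over the noetherian ring $\mathbb F_p[[J]]$. Its $J$-cohomology is finite in each degree, by Poincaré duality for an open normal uniform subgroup.

A tower of finite groups with finite limit is pro-constant. So the $E_2$-terms for $\mathbb F_p$, and hence the abutments, are pro-constant with finite value. In particular $V^s$ is finite. It has a filtration on whose graded pieces $\mathrm{Gal}_K$ acts by powers of the cyclotomic character, which gives the flag.

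Pro-constancy also gives $H^s(\mathcal Y,\mathcal O_C/p)=V^s\otimes\mathcal O_C/p$. The assertion about $\mathcal Q$ in Lemma 4.3 identifies this almost with $H^s(\mathcal Y,\mathcal O^+/p)$. Thus $R\Gamma(\mathcal Y,\mathbb F_p)\otimes\mathcal O\to R\Gamma(\mathcal Y,\mathcal O^{\flat+})$ is an almost isomorphism modulo $t$. Both sides are derived $t$-complete, so it is an almost isomorphism. ∎

## 5. The Lubin–Tate side

Fix $s$ and put $h=\min(s,d)$. By §2, it suffices to prove $H^s(G,\mathfrak m)=0$ under either of the following assumptions:

**(a)** $h\le p-2$;

**(b)** $h=d=p-1$, and all $H^j(G,A)$ are finite-dimensional.

In both cases $\min(s+1,d)\le p-1$. Limits and quotients of complexes below are derived.

### 5.1. Prismatic cohomology

Let $(P,I)$ be a bounded prism with a chosen generator of $I$, and let $S$ be a $p$-complete $P/I$-algebra. Derived prismatic cohomology $\Delta=\Delta_{S/P}$ is a functorial commutative algebra with a Frobenius $\varphi$. It commutes with completed base change in $P$. We use the following facts from [BS] and [BL].

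**(P1)** If the completed cotangent complex $\widehat L_{S/(P/I)}$ is a finite free module $\Omega^1$, then $H^*(\Delta/I)=\bigwedge^*\Omega^1$. Moreover, $\tau^{\le1}(\Delta/I)\simeq\widehat L_{S/P}[-1]$ functorially [BS, §§4, 6, 7].

**(P2)** For $(P,I)=(W,p)$, the Frobenius twist of $\Delta/p$ is the derived de Rham complex of $S/k$, compatibly with Frobenius [BS, §5].

**(P3)** Let $S$ be $p$-completely smooth of dimension $d$. Then $\varphi^*\Delta$ has a functorial Nygaard filtration $\mathcal N^\bullet$, which is a filtered module over $I^\bullet$. Frobenius induces maps $\mathcal N^m\to I^m\Delta$. The cone of this map has a finite filtration with pieces $\tau^{>i}(\Delta/I)$, for $m\le i<d$ [BS, §15; BL, §5.1]. In particular, Frobenius has an inverse up to $I^d$. These statements pass to completed filtered colimits.

**(P4)** For $P=A_{\inf}=W(\mathcal O)$, the completed perfection of $\Delta/p$ computes the arc-cohomology of the tilted structure sheaf on $\operatorname{Spf}S$ [BS, §8].

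Let $\mathfrak S=W[[t]]$, with $\varphi(t)=t^p$ and $I=(t-p)$. Map it to $A_{\inf}$ by $t\mapsto[p^\flat]$, and put $\Lambda=k[[t]]\subset\mathcal O$.

Continuous cochains form a cosimplicial ring $R^q=C(G^q,R)$. Its reduction $A^q=C(G^q,k)[[u_1,\dots,u_d]]$ has $p$-basis $u_1,\dots,u_d$. Hence $\widehat L_{R^q/W}$ is free on the $du_i$. The Cartier isomorphism holds for $A^q$, so its derived de Rham complex is $C(G^q,\Omega_A^\bullet)$. Define
$$\mathfrak M=\operatorname{Tot}(\Delta_{R^\bullet/\mathfrak S}/p),\qquad \mathfrak M_{\mathcal O}=\mathfrak M\widehat\otimes_\Lambda\mathcal O=\operatorname{Tot}(\Delta_{R^\bullet\widehat\otimes\mathcal O_C/A_{\inf}}/p).$$
The last equality can be checked modulo $t$, where it is flat base change.

By (P2), up to a Frobenius twist of scalars,
$$H^j(\mathfrak M/t)\cong H^j(G,\Omega_A^\bullet).\tag{5.1}$$

The maps $W\to\mathfrak S\to W$ split $\widehat L_{R^q/\mathfrak S}\to\widehat L_{R^q/W}$ functorially. So (P1) gives a functorial map $\Omega^1_{A^q}[-1]\to\Delta_{R^q/\mathfrak S}/(p,t)$. As in Deligne–Illusie [DI], antisymmetrizing and multiplying gives
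$$\bigoplus_{i<p}\Omega^i_{A^q}[-i]\simeq\tau^{<p}\big(\Delta_{R^q/\mathfrak S}/(p,t)\big).\tag{5.2}$$
Totalizing, we obtain
$$H^j(\mathfrak M/t)\cong\bigoplus_iH^{j-i}(G,\Omega_A^i)\qquad(j\le s+1).\tag{5.3}$$

### 5.2. Comparison with the generic fibre

For rational $0<\rho<1$, let $X_\rho\subset X$ be the $G$-stable polydisc $|u_i|\le|p|^\rho$. Put $S_\rho=\mathcal O_C\langle u_1/p^\rho,\dots,u_d/p^\rho\rangle$ and $S_\rho^q=C(G^q,S_\rho)$. The latter is a completed filtered colimit of finite products of copies of $S_\rho$. Define
$$\mathfrak N=\varprojlim_{\rho\to0}\operatorname{Tot}(\Delta_{S_\rho^\bullet/A_{\inf}}/p).$$
Functoriality gives maps commuting with $\varphi$ and $\mathrm{Gal}_K$:
$$\mathfrak M_{\mathcal O}\longrightarrow\mathfrak N\longrightarrow R\Gamma(\mathcal Y,\mathcal O^{\flat+}).$$

**Lemma 5.1.** *Each cohomology group of the cone of the second map is killed by a power of $t$.*

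*Proof.* Let $\Delta=\Delta_{S_\rho^q/A_{\inf}}$. Its perfection modulo $p$ is the completed colimit of the complexes $(\varphi^{-m})^*\Delta/p$. By (P3), the $m$-th transition map has an inverse up to $t^{d/p^m}$. So the cone of the map from $\Delta/p$ to its perfection has cohomology killed by $t^{2d}$.

By (P4), the perfection is almost $R\Gamma(X_\rho\times G^q,\mathcal O^{\flat+})$. Indeed, both are almost computed by the Čech complex of the perfectoid cover obtained by extracting $p$-power roots of the coordinates. The bound is uniform in $q$ and $\rho$. A bound in each degree therefore survives totalization and the limit. ∎

**Lemma 5.2.** *Let $j\le s+1$, and write $H^j(\mathfrak M/t)\cong k^\Sigma$ using (2.1) and (5.3). Then $H^j(\mathfrak M_{\mathcal O}/t)\to H^j(\mathfrak N/t)$ is almost the natural injection $k^\Sigma\otimes_k\mathcal O/t\to(\mathcal O/t)^\Sigma$.*

*Proof.* Extending (5.2) linearly gives compatible maps
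$$\bigoplus_{i<p}\Omega^i_{A^q}\otimes_{A^q}S_\rho^q/p\,[-i]\longrightarrow\tau^{<p}\big(\Delta_{S_\rho^q/A_{\inf}}/(p,t)\big).$$
Since $du=p^\rho d(u/p^\rho)$, their kernels and cokernels on cohomology are killed by $t^{d\rho}$. They become almost isomorphisms in the limit.

Next, $S_\rho^q/p=\bigoplus_\alpha C(G^q,\mathcal O/t)(u/p^\rho)^\alpha$. Each transition map kills all but finitely many summands. We may therefore replace the sum by a product without changing the derived limit. For fixed $\alpha$, the valuation of $p^{\rho|\alpha|}$ tends to zero. Hence
$$C(G^q,\mathcal O/t)[[u_1,\dots,u_d]]\longrightarrow\varprojlim_\rho S_\rho^q/p$$
is an almost isomorphism. Totalizing identifies $H^j(\mathfrak N/t)$ almost with
$$\bigoplus_i\varprojlim_m\Big(H^{j-i}(G,\Omega_A^i/\mathfrak m^m\Omega_A^i)\otimes_k\mathcal O/t\Big).$$
There is no $\varprojlim^1$ term, because the towers come from finite-dimensional spaces. ∎

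Apply $\varprojlim\operatorname{Tot}(-/p)$ to (P3), keeping the notation $\mathcal N^i$. Then $\mathcal N^0=\varphi^*\mathfrak N$. For $i\le h$, multiplication by $t^{h-i}$ on $\mathcal N^i$ factors through a map $\mathcal N^i\to\mathcal N^h$. The linearized Frobenius is the composite $\mathcal N^0\to\mathcal N^h\to\mathfrak N$, and
$$\operatorname{cone}(\mathcal N^h\to\mathfrak N)\ \text{ lies in degrees }>s.\tag{5.4}$$
(The cone is zero if $h=d$.) Consequently, $t^h$ kills the kernel of
$$\varphi^*H^j(\mathfrak N)\longrightarrow H^j(\mathfrak N)\tag{5.5}$$
for $j\le s+1$, and kills its cokernel for $j\le s$.

### 5.3. Finiteness and torsion

**Proposition 5.3.** *The space $H^j(\mathfrak M/t)$ is finite-dimensional for $j\le s$.*

*Proof.* Call an $\mathcal O$-module $E$ *small* if there is an integer $r$ such that $t^\varepsilon E'$ is generated by $r$ elements for every finitely generated $E'\subset E$ and every $\varepsilon>0$. Over a valuation ring, a finitely generated submodule of an $r$-generated module is $r$-generated. It follows that small modules are closed under submodules, quotients and extensions. They include finitely generated and almost zero modules, and they are stable under Frobenius twist.

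For an integer $b\ge1$, put
$$e(b)=\inf\{c\ge0: t^cH^j(\mathfrak N/t^b)\text{ is small}\}.$$
By Proposition 4.1 and Lemma 5.1, $e(b)$ is bounded independently of $b$.

We have $\varphi^*H^j(\mathfrak N/t^b)=H^j(\mathcal N^0/t^{pb})$. Multiplication by $t^h$ on this module factors through $H^j(\mathcal N^h/t^{pb})$. By (5.4), the latter embeds in $H^j(\mathfrak N/t^{pb})$. Therefore
$$p\,e(b)\le h+e(pb).$$
Iterating and using boundedness gives $e(1)\le h/(p-1)$. In case (a), this is less than 1.

In case (b), the cone of $\mathcal N^1\to\mathcal N^0$ is $\varprojlim\operatorname{Tot}(S_\rho^\bullet/p)$. By the proof of Lemma 5.2 and the finiteness hypothesis, its cohomology groups are small. Modulo small modules, we may thus replace $\mathcal N^0$ by $\mathcal N^1$ above. This replaces $h$ by $h-1$, and again $e(1)<1$.

If $\Sigma$ is infinite and $c<1$, then $t^c(\mathcal O/t)^\Sigma$ is not small. Lemma 5.2 now finishes the proof. ∎

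Write $M^j=H^j(\mathfrak M)$, let $T^j$ be its torsion submodule, and put $M=M^s/T^s$. The torsion estimate below is the one used for proper schemes in [Mi] and [LL].

**Proposition 5.4.**

1. *For $j\le s+1$, the module $T^j$ is finite-dimensional and killed by $t$, and $\varphi$ is bijective on it. In case (a) it is zero.*
2. *The $\Lambda$-module $M$ is finite free, and $t^h$ kills the cokernel of $\varphi^*M\to M$.*
3. *We have $H^s(\mathfrak M_{\mathcal O})=M^s\otimes_\Lambda\mathcal O$, and $M\otimes_\Lambda C^\flat\cong V^s\otimes C^\flat$ compatibly with $\varphi$ and $\mathrm{Gal}_K$.*

*Proof.* Each $M^j$ is derived $t$-complete. By Proposition 5.3 it is finitely generated for $j\le s$.

The $\Lambda$-module $\mathcal O$ is the completion of a free module, and is the union of its finite free direct summands. Completed direct sums are exact on derived complete $\Lambda$-modules. So $M^j\otimes\mathcal O\to H^j(\mathfrak M_{\mathcal O})$ is injective, and it is bijective when $M^j$ is finitely generated.

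By Lemma 5.2 and Proposition 5.3, the cone of $\mathfrak M_{\mathcal O}\to\mathfrak N$ is almost acyclic modulo $t$ in degrees $\le s$. By completeness, the cone itself is almost acyclic in those degrees. Thus $M^j\otimes\mathcal O\to H^j(\mathfrak N)$ is an almost isomorphism for $j\le s$, and is almost injective for $j=s+1$.

Part (2) now follows from (5.5). Part (3) follows from Lemma 5.1 and Proposition 4.1.

For $j\le s+1$, the last two results also show that $T^j$ has a finite exponent $t^a$. Then $\varphi^*T^j$ has exponent $t^{pa}$. By (5.5), the kernel of $\varphi^*T^j\to T^j$ is killed by $t^h$. Hence $pa\le a+h$. So $a\le1$, and $a=0$ in case (a).

It follows that $T^j$ is a quotient of $H^{j-1}(\mathfrak M/t)$, so it is finite-dimensional. If $0\ne x\in T^j$, then $1\otimes x\in\varphi^*T^j$ has annihilator $(t^p)$. Since $h<p$, this forces $\varphi(x)\neq0$. So $\varphi$ is bijective on $T^j$. ∎

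## 6. The Galois action and the end of the proof

Choose $g\in\mathrm{Gal}_K$ that moves the chosen $p$-th root of $p$. Then $g(t)=\epsilon t$, where $\epsilon=(1,\zeta_p,\dots)$ and $\zeta_p\neq1$. The element $\mu=\epsilon-1$ has valuation $p/(p-1)$. The next lemma is a version of the congruence for crystalline representations in [GLS].

**Lemma 6.1.** *We have $(g-1)M^s\subset\mu(M^s\otimes\mathcal O)$. Also, $g$ fixes the image of $H^s(\mathfrak M/t)$ in $H^s(\mathfrak M_{\mathcal O}/t)$.*

*Proof.* Consider the prismatic envelope
$$\mathfrak S'=W[[t,t']]\{z\}^\wedge,\qquad z=\frac{t'-t}{t-p}.$$
It receives two maps $i_1,i_2$ from $\mathfrak S$, sending $t$ to $t$ and to $t'$. Let $f_g:\mathfrak S'\to A_{\inf}$ send $(t,t')$ to $([p^\flat],g[p^\flat])$, and define $f_1$ likewise. By functoriality and base change, the composite of $\mathfrak M\to\mathfrak M_{\mathcal O}$ with $g$ is
$$\mathfrak M\xrightarrow{\,i_2\,}\mathfrak M\widehat\otimes_{\mathfrak S,i_1}\mathfrak S'\xrightarrow{1\otimes f_g}\mathfrak M_{\mathcal O}.$$
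The same description holds after reducing by the prism ideals. Since $t$ divides $\mu$, both assertions follow if $f_g\equiv f_1$ modulo $(p,\mu)$.

The elements $[p^\flat]-p$ and $([\epsilon]-1)/([\epsilon^{1/p}]-1)$ generate the same ideal. So $f_g(z)$ lies in the ideal generated by $[p^\flat]([\epsilon^{1/p}]-1)$. This ideal is stable under the $\delta$-operation, and its image in $\mathcal O$ is $(\mu)$. Thus all $f_g(\delta^jz)$ vanish modulo $(p,\mu)$, while $f_1(\delta^jz)=0$. The elements $\delta^jz$ topologically generate $\mathfrak S'$ over $i_1(\mathfrak S)$. ∎

Define a $k$-linear operator $\Theta$ on $M/t$ by reducing $(g-1)m/\mu$ modulo the maximal ideal of $\mathcal O$. It is well defined because $(g-1)(tm)\in t\mu(M\otimes\mathcal O)$. It plays the role of the Sen operator of [BL].

A finite-dimensional $k$-space with a Frobenius-semilinear operator is the direct sum of a nilpotent part and a *bijective part*.

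**Lemma 6.2.** *The kernel of $\Theta$ is the bijective part of $M/t$.*

*Proof.* We have $(g-1)\varphi(m)=\varphi((g-1)m)\in\mu^p(M\otimes\mathcal O)$. So $\Theta\varphi=0$, and the bijective part lies in $\ker\Theta$.

The Galois group of $K(p^{1/p^\infty})$ fixes $M$. By Proposition 5.4(3), $M[1/t]$ is the étale $\varphi$-module attached by Fontaine's equivalence to the restriction of $V^s$ to that group. The flag of Proposition 4.1 therefore gives a full flag in $M[1/t]$. Intersecting with $M$ gives saturated $\varphi$-stable submodules whose extensions to $\mathcal O$ are $g$-stable.

Since $k$ is algebraically closed, each graded piece has a basis $e$ with $\varphi(e)=t^ie$. By Proposition 5.4(2), $0\le i\le h\le p-1$. Write $g(e)=(1+c\mu)e$ with $c\in\mathcal O$. The identity $g\varphi=\varphi g$ gives
$$(1+c\mu)^{p-1}=\epsilon^i=(1+\mu)^i.$$
Hence $c\equiv-i$ modulo the maximal ideal, and $\Theta$ acts on this piece by $-i$.

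So $\dim\ker\Theta$ is at most the number of pieces with $i=0$. That number is the dimension of the bijective part. ∎

**Proposition 6.3.** *Frobenius is bijective on $\varphi(H^s(\mathfrak M/t))$.*

*Proof.* Let $x\in H^s(\mathfrak M/t)$. Frobenius lifts to a map $\mathfrak M/t\to\mathfrak M/t^p$, giving a class $\tilde x\in H^s(\mathfrak M/t^p)$. By Lemma 6.1, its image in $H^s(\mathfrak M_{\mathcal O}/t^p)$ is fixed by $g$.

Since $tT^{s+1}=0$, the reduction of $\tilde x$ modulo $t^{p-1}$ has zero boundary in $M^{s+1}$. It therefore lifts to some $y\in M^s$, and
$$(g-1)y\in t^{p-1}(M^s\otimes\mathcal O).$$
For odd $p$ we have $p-1>p/(p-1)$. So $\Theta$ kills the image of $y$ in $M/t$, and by Lemma 6.2 this image lies in the bijective part.

Frobenius is bijective on $T^s$, so $y$ modulo $t$ lies in the bijective part of $M^s/t$. Its image in $H^s(\mathfrak M/t)$ is $\varphi(x)$. Thus the image of $\varphi$ is the bijective part of $H^s(\mathfrak M/t)$. ∎

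**Proof of Theorem B.** Put $H=H^s(G,\Omega_A^\bullet)$. Let
$$\alpha:H\to H^s(G,A),\qquad \beta:H^s(G,A)\to H$$
be induced by the projection $\Omega^\bullet_A\to A$ and by $f\mapsto f^p$, respectively. Then $\alpha\beta=F$, and $\beta\alpha=\varphi$ under (5.1).

By (5.3), $\beta$ is injective. By (5.1), (5.3) and Proposition 5.3,
$$\dim H=\sum_i\dim H^{s-i}(G,\Omega_A^i)<\infty .$$
So the Hodge spectral sequence degenerates in total degree $s$, and $\alpha$ is surjective. Therefore $\beta$ identifies $H^s(G,A)$ with $\varphi(H)$, and carries $F$ to $\varphi$. By Proposition 6.3, $F$ is bijective on $H^s(G,A)$. It is then also bijective on the summand $H^s(G,\mathfrak m)$.

But $F^j(\mathfrak m)\subset\mathfrak m^{p^j}$. Every class in $H^s(G,\mathfrak m)$ therefore maps to zero in every $H^s(G,\mathfrak m/\mathfrak m^{p^j})$. By (2.1), $H^s(G,\mathfrak m)=0$. The reduction in §2 completes the proof. ∎
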